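\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ch}{\operatorname{Ch}}

\begin{document}

\title[Asymptotics and collapsing near a log canonical singularity]{Sharp asymptotics and collapsing of K\"ahler-Einstein metrics near an isolated log canonical singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

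\begin{abstract}
We determine the asymptotics of the K\"ahler-Einstein metrics constructed by Datar, Fu and Song near an isolated log canonical (non-log terminal) singularity of dimension $n$. Let $\nu-1$ be the dimension of the dual complex. We show that the potential is $-(n+\nu)\log(-\log|z|)+O(1)$, and more precisely $-(n+\nu)\log(-u)+o(1)$ for a plurisubharmonic function $u$ with a logarithmic pole. The metrics are complete, and they collapse at infinity to a $\nu$-dimensional metric cylinder that depends only on the singularity. No assumption is made on the resolution or on the curvature.
\end{abstract}

\maketitle

\section{Introduction}

K\"ahler-Einstein metrics exist on canonically polarized manifolds by the theorems of Aubin and Yau. They were constructed on canonically polarized varieties with klt singularities by Eyssidieux-Guedj-Zeriahi \cite{EGZ}, and with log canonical singularities by Berman-Guenancia \cite{BG}. The potential is bounded near a klt point. At a non-klt point it tends to $-\infty$, and the metric is expected to form a collapsing cusp. The cusp is well understood when a model metric is available, as for surfaces and complex hyperbolic cusps \cite{DFS,FHJ}. In this paper we describe it for every isolated log canonical singularity.

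Let $(X,p)\subset(\C^N,0)$ be an isolated log canonical algebraic singularity of dimension $n\ge2$ which is not log terminal. Let $\cU$ be a small strongly pseudoconvex neighborhood of $p$, and let $\Omega$ be the volume form defined by a generator of a Cartier multiple of $K_X$. We write $dd^c=\sqrt{-1}\partial\bar\partial$. The main theorem of Datar-Fu-Song \cite[Theorem 1.1]{DFS} says that, for any smooth boundary values, the equation
\begin{equation}\label{KE}
(dd^c\varphi)^n=e^{\varphi}\Omega\quad\text{on }\cU\setminus\{p\}
\end{equation}
has a unique smooth plurisubharmonic (PSH) solution such that, near $p$ and for all $\eps>0$,
\begin{equation}\label{old}
-(2n+\eps)\log(-\log|z|)-C_\eps\le\varphi\le C .
\end{equation}
They conjectured that the K\"ahler-Einstein metric $\omega=dd^c\varphi$ is complete near $p$, and proved this for $n=2$.

Let $\nu\in\{1,\dots,n\}$ be the largest number of divisors of discrepancy $-1$ that meet at a point of a log resolution, so that $\nu-1$ is the dimension of their dual complex. Put
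\[m=n+\nu .\]
On stable varieties, Di Nezza-Guedj-Guenancia \cite{DGG} proved the lower bound in \eqref{old} with coefficient $m+\eps$, and Tang \cite{Tang} reduced the loss to iterated logarithms. When there is a resolution all of whose discrepancies are $-1$, Tang also obtained, under further conditions on that resolution, a lower bound without loss and an upper bound whose coefficient at an isolated point is $n+1$. Our first result gives matching bounds in general.

We scale the Riemannian metric $g$ of $\omega$ so that its Laplacian is $\Delta=\tr_\omega dd^c$. Then $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$ for real $f$.

\begin{theorem}\label{main1}
Let $\varphi$ be the solution of \eqref{KE} and \eqref{old}, with any boundary values. There is a constant $C$ such that the following hold near $p$.
\begin{enumerate}
\item $\big|\varphi+(n+\nu)\log(-\log|z|)\big|\le C$.
\item $|\nabla\varphi|\le C$. In particular $g$ is complete near $p$.
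\item $C^{-1}\le(-\log|z(x)|)^{n}\operatorname{Vol}B_g(x,1)\le C$, and any two points with the same value of $|z|$ are at distance at most $C$.
\end{enumerate}
\end{theorem}

Item (2) proves \cite[Conjecture 1.1]{DFS} in all dimensions. For the global metrics on projective log canonical pairs, Fu-Song \cite{FS} recently proved by another method that the non-klt locus is at infinite distance.

The bounded error in (1) can also be described. Let $\cP$ be the set of functions $c\log\sum_j|f_j|^2$, where $c>0$ is rational and the $f_j$ are finitely many polynomials having $p$ as an isolated common zero on $X$.

\begin{theorem}\label{main2}
For every $\eps>0$ there is $u_\eps\in\cP$ such that $|\varphi+m\log(-u_\eps)|\le\eps$ near $p$. Consequently there is a PSH function $u$ near $p$, independent of the boundary values, such that $u/\log|z|$ lies between two positive constants and
\[\varphi=-(n+\nu)\log(-u)+o(1)\quad\text{at }p.\]
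\end{theorem}

For surfaces, the Gromov-Hausdorff limits at the cusp are computed in \cite[Corollary 1.1]{DFS} from the locally symmetric models. Spotti \cite{Sp} conjectured that in general the cusp collapses to a canonical metric on the product of $\R$ and the dual complex. We prove that the limit is canonical, is a product, and has the predicted dimension.

\begin{theorem}\label{main3}
There is a compact geodesic space $Z$, depending only on $(X,p)$, such that for any $x_j\to p$ a subsequence of $(\cU\setminus\{p\},g,x_j)$ converges in the pointed Gromov-Hausdorff topology to the metric product $\R\times Z$. This limit has dimension $\nu$ in the sense of Colding-Naber. In particular $Z$ is a point if and only if $\nu=1$. Moreover,
\[\limsup_{x\to p}|\nabla\varphi|^2(x)=m,\qquad d_g(x,\partial\cU)=(\sqrt m+o(1))\log(-\log|z(x)|).\]
\end{theorem}

The distance on $\R\times Z$ is obtained from a Dirichlet form on the cone over the dual complex. We do not prove that $Z$ is homeomorphic to the dual complex.

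\begin{corollary}\label{cor}
Theorems \ref{main1}--\ref{main3} hold for every K\"ahler metric $\omega$ on a punctured neighborhood of $p$ which satisfies $\operatorname{Ric}(\omega)=-\omega$ and is complete near $p$, with $\varphi=\log(\omega^n/\Omega)$.
\end{corollary}

\begin{remark}\upshape
We treat the regions where $-\log|z|$ is comparable to $s$, for $s\to\infty$, like the fibers of a degeneration. Several ideas come from that subject. Proposition \ref{skoda} is a local counterpart of Y.~Li's uniform Skoda inequality \cite{Li1}. Theorem \ref{main2} is a counterpart of his convergence theorem for Calabi-Yau potentials \cite{Li2}, and it likewise uses Demailly's approximation by holomorphic functions. Lemma \ref{limits}(1) is a version of a computation of Boucksom-Jonsson \cite{BJ}. The volume bound uses the auxiliary equation of Fu-Guo-Song \cite{FGS}, see also \cite{FS}. The test function in the gradient estimate is modeled on B\l ocki's \cite{Bl}, and Lemma \ref{dense} is suggested by the differentiability theorem of Berman-Boucksom \cite{BB}.
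\end{remark}

The paper is organized as follows. Section 2 contains the sharp $C^0$-estimate. In Section 3 we finish the proof of Theorem \ref{main1} and deduce Corollary \ref{cor}. Theorems \ref{main2} and \ref{main3} are proved in Sections 4 and 5. Section 6 discusses what remains open.

\section{The sharp $C^0$-estimate}

\subsection{The set-up.}
After shrinking and dilating, we may assume that $\cU=X\cap\{|z|<1\}$, that $\varphi$ is smooth on $\overline\cU\setminus\{p\}$, and that the positive level sets of $|z|$ are smooth and connected. Put $t=-\log|z|^2$. For $\Lambda\ge2$ define
\[A_s^\Lambda=\{s/\Lambda\le t\le\Lambda s\},\qquad\varphi_s=\varphi+m\log s,\qquad\mu_s=s^{-\nu}\Omega,\qquad V_s=s^n\omega^n=e^{\varphi_s}\mu_s .\]
We call $A_s^\Lambda$ an annulus. The parameter $s$ is always large. Constants may depend on $\Lambda$ but never on $s$.

Let $\pi:Y\to X$ be a composition of blow-ups over $p$ such that $Y$ is smooth, $\mathfrak m_p\mathcal O_Y$ is invertible, and $D=\pi^{-1}(p)=\bigcup D_i$ has simple normal crossings. Let $\theta$ be a K\"ahler form on $Y$. Fix finitely many relatively compact charts $\{|w_i|<5\}$ in $\pi^{-1}(\cU)$, centered on $D$, whose unit polydiscs cover $D$ and in which $D=\{w_1\cdots w_k=0\}$. Write $w_i=e^{-y_i/2+\sqrt{-1}\vartheta_i}$. On each unit polydisc,
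\begin{equation}\label{chart}
t=\sum_{i\le k}m_iy_i+O(1),\qquad\Omega\asymp\prod_{i=1}^ne^{-a_iy_i}\,dy_i\,d\vartheta_i .
\end{equation}
Here $m_i>0$, the $a_i\ge0$ with $i\le k$ are the log discrepancies, and $a_i=1$ for $i>k$. At most $\nu$ of the $a_i$ vanish in each chart, and exactly $\nu$ vanish in some chart. Hence $\mu_s(A_s^\Lambda)\asymp1$, which also shows that $\nu$ is independent of $\pi$. For $y\in\R_{\ge0}^n$, let $P_y$ be the closed polydisc with radii $e^{-y_i/2}$, and let $T_y$ be its distinguished torus with the invariant probability measure.

We use two further results of \cite{DFS}. By \cite[Proposition 2.2 and Lemma 2.5]{DFS},
\begin{equation}\label{poly}
|\nabla\varphi|_\theta+\tr_\theta\omega\le e^{Ct}\quad\text{on }\{t\ge1\}.
\end{equation}
By \cite[Theorem 1.3]{DFS}, if two K\"ahler-Einstein metrics with Einstein constant $-1$ are complete near $p$, then the ratio of their volume forms tends to $1$ at $p$.

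\subsection{PSH functions on annuli.}
Call a function on $A_s^{2\Lambda}$ \emph{admissible} if it has the form $H(\psi_1,\dots,\psi_k)$, where the $\psi_j$ are smooth and PSH, and where $k$, $\sup|\psi_j|$ and $\|H\|_{C^2}$ are bounded by a given constant $M$. Since $-t$ is PSH, cut-off functions $\chi(t/s)$ are admissible.

\begin{lemma}\label{CLN}
If $\psi_1,\dots,\psi_n$ are smooth and PSH on $A_s^{2\Lambda}$, then
\begin{equation}\label{cln}
s^n\int_{A_s^\Lambda}dd^c\psi_1\wedge\dots\wedge dd^c\psi_n\le C_\Lambda\prod_j\sup|\psi_j|.
\end{equation}
Let $h_j,h_j'$ be admissible, with $h_0$ supported in $A_s^\Lambda$. With $C=C(\Lambda,M)$ we have
\begin{equation}\label{cont}
s^n\Big|\int h_0\Big(\bigwedge_{j=1}^n dd^ch_j-\bigwedge_{j=1}^n dd^ch_j'\Big)\Big|\le C\max_{j\ge1}\sup|h_j-h_j'|.
\end{equation}
If $f$ is admissible and $\psi$ is smooth and PSH with $|\psi|\le M$, then
\begin{equation}\label{energy}
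s^n\int_{A_s^\Lambda}df\wedge d^cf\wedge(dd^c\psi)^{n-1}\le C\sup|f|.
\end{equation}
\end{lemma}

\begin{proof}
The form $\beta=dd^c(-\log t)=-dd^ct/t+dt\wedge d^ct/t^2$ is semipositive, and $\pm dd^c\chi(t/s)\le C\beta$ for a cut-off function $\chi$. The flux $\int_{t=a}d^c(-t)\wedge(-dd^ct)^{n-1}$ is positive and decreasing in $a$, so Stokes' theorem gives $\int_{t\ge a}\beta^n\le Ca^{-n}$. Integrating by parts $n$ times with nested cut-offs proves \eqref{cln}.

An admissible function $h=H(\psi_1,\dots,\psi_k)$ satisfies $\pm dd^ch\le C\sum dd^ce^{\psi_j}$. Thus \eqref{cont} follows from \eqref{cln} by changing one factor at a time and moving $dd^c$ onto $h_0$. For \eqref{energy}, use $df\wedge d^cf=\frac12dd^cf^2-f\,dd^cf$ and a cut-off.
\end{proof}

\begin{lemma}\label{OT}
There is $C_0$ with the following property. If $\psi\le0$ is PSH on $\cU$, $1\le t(x)<\infty$ and $\psi(x)>-\infty$, then there is $F\in\mathcal O(\cU)$ with
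\[F(x)=1,\qquad\int_\cU|F|^2e^{-\psi}\Omega\le e^{C_0t(x)-\psi(x)}.\]
Moreover, let $E_L$ be a space of polynomials mapping isomorphically onto $\mathcal O_{X,p}/\mathfrak m_p^L$, and let $f\in E_L$ be congruent to $F$. Then $|F-f|^2\le C_Le^{-Lt}\int_\cU|F|^2\Omega$ on $\{t\ge1\}$.
\end{lemma}

\begin{proof}
Suppose $\Omega$ is defined by a generator of $rK_X$. For a coordinate projection $\ell:X\to\C^n$, the pull-back of Lebesgue measure is $|J_\ell|^{2/r}\Omega$ with $J_\ell$ holomorphic. The $J_\ell$ have no common zero except $p$, so $|J_\ell(x)|\ge e^{-Ct(x)}$ for some $\ell$. Choose $i$ with $z_i(x)\ne0$. On the Stein manifold $\cU\cap\{z_iJ_\ell\ne0\}$, the map $\ell$ is a local biholomorphism with bounded image. Apply the Ohsawa-Takegoshi theorem \cite{OT} successively to the $n$ hypersurfaces $\ell_j=\ell_j(x)$, with weight $\psi+\frac1r\log|J_\ell|^2$, starting from the indicator function of $x$. This gives $F$ with the stated bound. It extends to $\cU\setminus\{p\}$ by the $L^2$ bound, and to $p$ by normality.

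By Cartan's Theorem B and the open mapping theorem, $F$ extends to the unit ball of $\C^N$ with $\sup_{|z|\le0.9}|F|^2\le C\int_\cU|F|^2\Omega$. Taylor's formula gives the last assertion.
\end{proof}

\begin{lemma}\label{torus}
If $u\le0$ is PSH on $\{|w_i|<4\}$ and $1\le q<\infty$, then $\|u\|_{L^q(T_y)}\le C_q|\sup_{T_y}u|$ for all $y\in\R^n_{\ge0}$.
\end{lemma}

\begin{proof}
The supremum of $u$ over a torus in the last $n-1$ variables is subharmonic in $w_1$. By induction we may therefore take $n=1$. Rescale to the unit disc and a circle $S$ of radius $r\le1/4$. By the Riesz decomposition, Harnack's inequality and Minkowski's inequality, it suffices to show that the positive Green function satisfies $\|G(\cdot,\zeta)\|_{L^q(S)}\le C\inf_SG(\cdot,\zeta)$. For $|\zeta|\ge1/2$ this is Harnack's inequality. For $|\zeta|\le1/2$ we have $G\ge c>0$ on $S$ and
\[G(w,\zeta)=-\log\max(r,|\zeta|)-\log\frac{|w-\zeta|}{\max(r,|\zeta|)}+O(1).\]
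The middle term is bounded from below and is bounded in $L^q(S)$. The claim follows.
\end{proof}

\begin{proposition}\label{skoda}
For every PSH function $u\le0$ on $\cU$ and $1\le q<\infty$,
\[\|u\|_{L^q(A_s^\Lambda,\mu_s)}\le C_{q,\Lambda}\big|\sup_{t\ge s}u\big|.\]
\end{proposition}

\begin{proof}
We may assume that the supremum is $-1$. It is attained at a point $x$ with $t(x)=s$. Lemma \ref{OT} gives $F$ with $F(x)=1$ and $\int|F|^2e^{-su}\Omega\le e^{(C_0+1)s}$. Fix an integer $L\ge C_0+2$. The polynomial $f\in E_L$ congruent to $F$ satisfies $|f(x)|\ge1/2$, so its norm in $E_L$ is bounded from below.

Since $(X,p)$ is normal, there is $L'$ such that any germ at $p$ whose pull-back vanishes to order $L'$ at the center of a chart lies in $\mathfrak m_p^L$ (Chevalley's lemma, or \cite{Iz}). Thus $f$ is a linear function of the Taylor coefficients of $F\circ\pi$ of order less than $L'$. In each chart one of these coefficients therefore has modulus at least $c>0$. Orthogonality of monomials and \eqref{chart} give $\int_{P_y}|F|^2\Omega\ge ce^{-C|y|}$. Comparing with the upper bound, we get
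\[\sup_{T_y}u=\sup_{P_y}u\ge-C(1+|y|/s).\]
Apply Lemma \ref{torus} and integrate in $y$ using \eqref{chart}.
\end{proof}

\subsection{The two-sided bound.}

\begin{proposition}\label{lower}
We have $\varphi\ge-m\log t-C$ on $\{t\ge1\}$.
\end{proposition}

\begin{proof}
Let $\sigma_i$ define $D_i$ and put $x_i=-\log|\sigma_i|^2\ge0$. Choose $b_i>0$ such that $-\sum b_iD_i$ is $\pi$-ample, and $\gamma\in(0,1]$ not exceeding any positive $a_i$. For suitable hermitian metrics, small $\delta_0$ and large $C',C''$, the function
\[T=\sum b_ix_i-\delta_0\sum e^{-\gamma x_i}-C'|z|^2+C''\]
satisfies $T\ge1$, $T\asymp1+t$, and
\[\theta':=-dd^cT\ge c\Big(\theta+\sum e^{-\gamma x_i}dx_i\wedge d^cx_i\Big)\quad\text{on }\overline\cU\setminus\{p\}.\]
The functions $q_i=x_i/T$ are bounded, and
\[T\,dd^cq_i=dd^cx_i+q_i\theta'-dq_i\wedge d^cT-dT\wedge d^cq_i .\]
Since $dd^c(-\log T)=\theta'/T+dT\wedge d^cT/T^2$, the Cauchy-Schwarz inequality gives
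\[dd^cq_i^2\ge dq_i\wedge d^cq_i-C\,dd^c(-\log T).\]
Put $\psi=-m\log T+\delta\sum q_i^2$ with $\delta$ small. As $dx_i/T=dq_i+q_i\,dT/T$, we obtain
\[dd^c\psi\ge c\Big(\frac{\theta'}T+\sum\frac{dx_i\wedge d^cx_i}{T^2}\Big).\]
In a chart, the right side dominates $c\sum\lambda_i\sqrt{-1}dw_i\wedge d\bar w_i$, where $\lambda_i=|w_i|^{2a_i-2}/T$ if $a_i>0$ and $\lambda_i=|w_i|^{-2}/T^2$ if $a_i=0$. Hence $(dd^c\psi)^n\ge cT^{-n-\nu}\Omega$. After subtracting a constant from $\psi$, we have $(dd^c\psi)^n\ge e^\psi\Omega$, and $\psi\le\varphi$ on $\partial\cU$.

By \eqref{old}, $\varphi-\psi+\eps T\to+\infty$ at $p$. At an interior minimum of this function we have $dd^c\varphi\ge dd^c\psi$, and so $\varphi\ge\psi$ there. Thus $\varphi-\psi+\eps T\ge0$ everywhere. Let $\eps\to0$.
\end{proof}

\begin{proposition}\label{upper}
We have $\varphi\le-m\log t+C$ on $\{t\ge1\}$.
\end{proposition}

\begin{proof}
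Let $K(s)=\sup_{t=s}\varphi_s=\sup_{t\ge s}\varphi_s$, and suppose it is unbounded from above. Then there are arbitrarily large $s$ for which $K:=K(s)$ is arbitrarily large and $K(\sigma)\le K$ for $1\le\sigma\le s$. Fix a small $\tau>0$ and put $b=m\log(1/\tau)$. Then $\varphi_s-K\le b$ on $\{t\ge\tau s\}$. Hence
\[u=\begin{cases}\max\{\varphi_s-K,\ 2b-bt/(\tau s)\},&t\ge\tau s,\\ 2b-bt/(\tau s),&t\le\tau s,\end{cases}\]
is PSH on $\cU$, with $u\le2b$ and $\sup_{t\ge s}u\ge0$. By Proposition \ref{skoda} applied to $u-2b$, we have $u\ge-C'b$ on half of $A_s^2$ with respect to $\mu_s$, where $C'$ is independent of $\tau$. Choose $\tau$ so that $2-1/(2\tau)<-C'$. On that half of $A_s^2$ we must then have $\varphi_s\ge K-C'b$. Therefore $V_s(A_s^2)\ge ce^K$.

On the other hand, $-C\le\varphi_s\le K+m\log4$ on $A_s^4$ by Proposition \ref{lower}. So \eqref{cln} gives $V_s(A_s^2)\le C(K+C)^n$. This is impossible for large $K$.
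\end{proof}

We have proved that
\begin{equation}\label{C0}
|\varphi_s+m\log(t/s)|\le C_1\quad\text{on }\{t\ge1\}.
\end{equation}
In particular $\varphi_s$ is admissible, and $V_s\asymp\mu_s$ on annuli.

\section{Gradient and volume estimates}

Put $Q=|\nabla\varphi|^2$, and let $S$ be the norm of the covariant derivative $\varphi_{ij}$ of type $(2,0)$. Since $\varphi_{i\bar j}=g_{i\bar j}=-R_{i\bar j}$, the Bochner formula gives
\begin{equation}\label{bochner}
\Delta Q=S^2+n-Q,\qquad|\nabla Q|\le\sqrt Q\,(S+1).
\end{equation}

\begin{proposition}\label{grad}
$Q$ is bounded on $\{t\ge1\}$.
\end{proposition}

\begin{proof}
By Cauchy-Schwarz, $|\nabla Q|^2\le(1+Q)(S^2+Q)$, so $\Delta\log(1+Q)\ge-2$. The function $\psi_0=-m\log t$ satisfies $\Delta\psi_0\ge|\nabla\psi_0|^2/m$, and $f=\varphi-\psi_0$ is bounded. Hence
\[\Delta e^{-f}=e^{-f}(\Delta\psi_0-n+|\nabla f|^2)\ge e^{-f}\Big(\frac Q{m+1}-n\Big).\]
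It follows that $W=\log(1+Q)+e^{-f}$ is subharmonic wherever it is large. For a large constant $B$, the function $w=(W-B)_+$ is thus subharmonic on $\{t\ge1\}$ and vanishes near $\{t=1\}$. By \eqref{poly} and the equation, $\omega\ge e^{-Ct}\theta$ and so $w\le Ct$.

Let $\chi_s=\chi(t/s)$ equal $1$ for $t\le s$ and $0$ for $t\ge2s$. By \eqref{energy}, $\int|\nabla\chi_s|^2\omega^n\le Cs^{-n}$. Integration by parts gives
\[\int\chi_s^2|\nabla w|^2\omega^n\le2\int\chi_sw|\nabla w||\nabla\chi_s|\omega^n\le Cs^{1-n/2}\Big(\int_{s\le t\le2s}\chi_s^2|\nabla w|^2\omega^n\Big)^{1/2}.\]
Since $n\ge2$, this shows first that $\int|\nabla w|^2\omega^n$ is finite and then, as $s\to\infty$, that it is zero. So $w=0$.
\end{proof}

Since $\varphi\to-\infty$ at $p$, the metric is complete near $p$. By \eqref{C0} there is $\kappa\ge2$ such that unit balls centered in $A_s^\Lambda$ lie in $A_s^{\kappa\Lambda}$. Also, cut-off functions $\chi(\varphi_s)$ have bounded gradient and Laplacian.

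\begin{proposition}\label{vol}
For $x\in A_s^\Lambda$ we have $V_s(B(x,1))\asymp1$. The diameter of $A_s^\Lambda$, as a subset of $(\cU\setminus\{p\},g)$, is bounded.
\end{proposition}

\begin{proof}
Let $B=B(x,1)$ and $v=V_s(B)$. Since $B\subset A_s^{\kappa\Lambda}$, we have $v\le C$. By \cite[Theorem A]{GGZ}, the Dirichlet problem with bounded density is solvable on $\cU$. So there is a continuous PSH function $\psi$ with
\[(dd^c\psi)^n=v^{-1}\mathbf 1_B\,\omega^n,\qquad\psi|_{\partial\cU}=0 .\]
Its total mass is $s^{-n}$. Let $M=-\sup_{t\ge s}\psi>0$ and $u=\frac M2\max(-t/s,-1)$. Then $\psi<u$ on $\{t\ge s\}$. On this set $(dd^cu)^n$ has mass at least $cM^ns^{-n}$, because $X$ has positive Lelong number at $p$. The comparison principle gives $M\le C$. By Proposition \ref{skoda}, $\int_B|\psi|^{2n}dV_s\le C$.

The mixed Monge-Amp\`ere inequality \cite{Di} gives $\Delta\psi\ge nv^{-1/n}$ on $B$. For $x'\in B(x,1/2)$, Laplacian comparison shows that $\psi-cv^{-1/n}d(x',\cdot)^2$ is subharmonic on $B(x',1/2)$. Hence $\psi(x')\le-cv^{-1/n}/4$. By Bishop-Gromov,
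\[C\ge cv^{-2}V_s(B(x,1/2))\ge c'v^{-1}.\]
This is the lower bound. It follows that the connected set $A_s^\Lambda$ is covered by a bounded number of balls of radius $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} and Corollary \ref{cor}]
The theorem consists of \eqref{C0} and Propositions \ref{grad} and \ref{vol}. Let $\omega'$ be as in the corollary and $\varphi'=\log(\omega'^n/\Omega)$. Then $\omega'=dd^c\varphi'$, and $\varphi'$ solves \eqref{KE}. Both metrics are complete, so $\varphi'-\varphi\to0$ at $p$ by \cite[Theorem 1.3]{DFS}. Thus $\varphi'$ satisfies \eqref{old}. On a smaller domain it is therefore the solution of \cite{DFS} with its own boundary values, and all three theorems apply to it.
\end{proof}

The volume bound lets us pass from integral estimates to uniform ones.

\begin{lemma}\label{mean}
If $w$ is smooth and $\Delta w\ge-M$ on $A_s^{\kappa\Lambda}$, then for $0<r\le1$,
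\[\sup_{A_s^\Lambda}w\le Cr+Cr^{-2n}\int_{A_s^{\kappa\Lambda}}w_+\,d\mu_s,\qquad C=C(\Lambda,M).\]
\end{lemma}

\begin{proof}
For $x\in A_s^\Lambda$, the function $w+\frac Mn(\varphi-\varphi(x))$ is subharmonic and differs from $w$ by $O(r)$ on $B(x,r)$. Apply the Li-Schoen mean value inequality \cite{LS} to its positive part, and use $V_s(B(x,r))\ge cr^{2n}$.
\end{proof}

\section{Asymptotics of the potential}

\subsection{Model functions.}
Every $u\in\cP$ is smooth and PSH on a punctured neighborhood of $p$, with $u\asymp-t$. Also $-t\in\cP$. A \emph{model function} $h$ is a family
\[h^s=H(u_1/s,\dots,u_k/s),\qquad u_j\in\cP,\quad H\in C^\infty((-\infty,0)^k).\]
Let $\cA$ be the algebra of model functions for which $H$ has compact support. Each of these is supported in an annulus. Conversely, the product of a model function with a compactly supported cut-off $\chi(t/s)$ agrees for large $s$ with an element of $\cA$.

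To each component of an intersection of $\nu$ divisors $D_i$ of log discrepancy $0$, associate the cone of monomial valuations $v_\eta$ with weights $\eta\in\R^\nu_{\ge0}\setminus\{0\}$. Let $\cC$ be the union of these cones. It is the cone over the top-dimensional part of the dual complex. For $u=c\log\sum|f_j|^2$ put $v(u)=c\min_jv(f_j)$, and for a model function put
\[\hat h(v)=H(-v(u_1),\dots,-v(u_k)).\]

\begin{lemma}\label{limits}
Let $h\in\cA$ and let $h_1,\dots,h_n$ be model functions. As $s\to\infty$:
\begin{enumerate}
\item $\int h^s\,d\mu_s\to\int_\cC\hat h\,d\lambda$, where $\lambda$ is a fixed measure equal to a positive multiple of Lebesgue measure on each cone;
\item $s^n\int h^s\,dd^ch_1^s\wedge\dots\wedge dd^ch_n^s$ converges;
\item $\sup_{A_s^\Lambda}h_1^s$ converges.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use a partition of unity, and in a chart let $I=\{i:a_i=0\}$. The contribution of the chart is $O(s^{|I|-\nu})$. If $|I|=\nu$, substitute $y_i=s\eta_i$ for $i\in I$. For almost every $\eta$ and almost every value of the other variables, a holomorphic function $f\not\equiv0$ has a single dominant monomial in $(w_i)_{i\in I}$. Thus $s^{-1}\log|f|^2\to-v_\eta(f)$, and dominated convergence applies.

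(2) Pass to a higher resolution on which, in each chart, every $u_j$ involved is a linear form in the $y_i$ plus a smooth function. Then $dd^cu_j$ is smooth and $\partial u_j$ has logarithmic poles. Each $dd^ch_i^s$ is a combination of the forms $dd^cu_j/s$ and $\partial u_j\wedge\bar\partial u_{j'}/s^2$. So the integrand is a sum of terms
\[s^{-l}\,G(u_1/s,\dots,u_k/s)\,a(w)\prod_{i\in I}w_i^{-1}\prod_{i\in J}\bar w_i^{-1}\,d\mathrm{vol},\qquad|I|,|J|\le l,\]
with $G$ and $a$ smooth and compactly supported. Such a term has integral $O(s^{|I\cap J|-l})$. If $I=J$ and $|I|=l$, the integral converges by the substitution used in (1).

(3) Include $-t$ among the $u_j$. On the same resolution, the image of $A_s^\Lambda$ under $(u_j/s)_j$ converges in Hausdorff distance to a finite union of polytopes.
\end{proof}

It is important that the set $\cH$ in the next lemma does not depend on $s$.

\begin{lemma}\label{approx}
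Given $\Lambda,M,\eps$, there is a finite set $\cH$ of PSH model functions, each within $\eps$ of a function $\max_j(u_j/s+c_j)$ with $u_j\in\cP$ and $c_j\in\R$, which has the following property. If $s$ is large and $\psi$ is PSH on $\cU$ with $|\psi+m\log(t/s)|\le M$ on $\{t\ge1\}$, then some $\phi\in\cH$ satisfies
\[\phi^s\ge\psi-\eps\ \text{ on }A_s^\Lambda,\qquad\int_{A_s^\Lambda}(\phi^s-\psi)_+\,d\mu_s\le\eps .\]
\end{lemma}

\begin{proof}
Write $A=A_s^\Lambda$. For a large constant $a=a(\Lambda,M)$ let $b=a(1-2\Lambda t/s)$. Replace $\psi$ by $\max(\psi,b,-a)$ on $\{t\ge s/(4\Lambda)\}$ and by $b$ elsewhere. The new function is PSH, is bounded by $a$, and equals the old one on $A$. After subtracting $a$ and changing $M$, we may assume $-M\le\psi\le0$ on $\cU$.

\smallskip\noindent\textbf{Step 1: Peak functions of bounded degree.}
Fix a large integer $k$ and an integer $L\ge\Lambda(C_0\Lambda+2kM+1)$. On $E=E_L$ define
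\[\|f\|_s^2=\int_A|f|^2e^{-ks\psi}d\mu_s .\]
For $x\in A$, apply Lemma \ref{OT} with weight $ks\psi$. By the choice of $L$, we have $|F-f|^2\le Ce^{-s-kMs}$ on $A$. So there is $f\in E$ with
\begin{equation}\label{peak}
|f(x)|\ge1/2,\qquad\|f\|_s^2\le3e^{C_0\Lambda s-ks\psi(x)}.
\end{equation}

\smallskip\noindent\textbf{Step 2: Finitely many Taylor coefficients control $E$.}
In a chart write $f=\sum\ell_\alpha(f)w^\alpha$ with $\ell_\alpha\in E^*$. The $\C[w]$-module generated by the $\ell_\alpha w^\alpha$ is generated by those with $\alpha$ in a finite set $\Sigma$. Hence each $\ell_\beta$ is a linear combination of the $\ell_\alpha$ with $\alpha\in\Sigma$ and $\alpha\le\beta$, with coefficients $O(\|\ell_\beta\|)$. Put $M_f(w)=\max_{\alpha\in\Sigma}|\ell_\alpha(f)w^\alpha|$. Since $\sum4^{|\beta|}\|\ell_\beta\|<\infty$, we get
\begin{equation}\label{mono}
|f|\le CM_f\ \text{ on }\{|w_i|\le4\},\qquad\int_{T_y}\big|\log|f|-\log M_f\big|\le C\quad(f\ne0,\ y\in\R_{\ge0}^n).
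\end{equation}
For the second bound, rescale $P_y$ to the unit polydisc and apply Lemma \ref{torus} to $\log|f|$ minus a constant. The first bound and Cauchy's inequality show that the supremum of $|f|$ on $4P_y$ and its supremum on $T_y$ are both comparable to $M_f|_{T_y}$.

\smallskip\noindent\textbf{Step 3: Choice of a basis.}
Let $\mathcal L$ be the finite set of nonzero forms $\ell_\alpha$, $\alpha\in\Sigma$, from all charts. It spans $E^*$. Order $\mathcal L$ by increasing dual norm $\|\ell\|_s$, and extract a basis $\ell_1,\dots,\ell_d$ by keeping each form that is independent of the earlier ones. The dual basis $f_1,\dots,f_d$ belongs to a finite set independent of $s$ and $\psi$. Put $F_j=\|\ell_j\|_sf_j$.

If $\ell\in\mathcal L$ and $\ell(f_j)\ne0$, then $\|\ell_j\|_s\le\|\ell\|_s$. Hence $|\ell(F_j)|\le C\|\ell\|_s$ for all $\ell\in\mathcal L$. Choose $e_\ell\in E$ with $\|e_\ell\|_s=1$ and $\ell(e_\ell)=\|\ell\|_s$. In each chart we then have $|F_j|\le C\max_\ell M_{e_\ell}$. Since $\int_A(\log|e_\ell|^2-ks\psi)_+d\mu_s\le1$, the second bound in \eqref{mono} shows that the function $\Psi=\frac1{ks}\log\max_j|F_j|^2$ satisfies
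\[\int_A(\Psi-\psi)_+\,d\mu_s\le C/s .\]
On the other hand, $|f(x)|\le d\,\|f\|_s\max_j|F_j(x)|$ for all $f\in E$. So \eqref{peak} gives $\Psi\ge\psi-C_0\Lambda/k-O(1/s)$ on $A$.

\smallskip\noindent\textbf{Step 4: Rounding.}
By \eqref{mono} and Jensen's inequality, $\|\cdot\|_s$ is within a factor $e^{Cs}$ of a fixed norm. Thus the numbers $c_j=\frac1{ks}\log\|\ell_j\|_s^2$ are bounded. Put
\[u_j=\tfrac1k\log\big(|z|^2(|f_j|^2+|z|^{2L'})\big)\in\cP,\]
with a fixed $L'$ so large that $c_j-L'/(k\Lambda)\le-M$. On $A$ we have
\[\Psi-\Lambda/k\le\max_j(u_j/s+c_j)\le\max(\Psi,-M)+O(1/s).\]
Take $k$ large, round the $c_j$ to a fine grid, and replace the maximum by a regularized maximum.
\end{proof}

\subsection{Convergence and homogeneity.}

\begin{proposition}\label{conv}
For all $\Lambda$ and $\eta>0$ there are finitely many $u_j\in\cP$ and $c_j\in\R$ such that, for all large $s$,
\[\big|\varphi_s-\max_j(u_j/s+c_j)\big|\le\eta\quad\text{on }A_s^\Lambda .\]
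\end{proposition}

\begin{proof}
We may assume $\eta<1$. We choose $\delta>0$, $\Lambda'>\kappa\Lambda$ and $\eps\in(0,\eta)$ in this order. We have $\Delta(\phi^s-\varphi_s)\ge-n$ whenever $\phi$ is PSH. So Lemmas \ref{approx} and \ref{mean} give a finite set $\cH$, and for each large $s$ an element $\phi\in\cH$, with
\[|\varphi_s-\phi^s|\le\eps\quad\text{on }A_s^{4\Lambda'}.\]
Discard the elements that are assigned only to a bounded set of $s$. By Lemma \ref{limits}(3) and \eqref{C0}, the others satisfy $|\phi^s+m\log(t/s)|\le C_1+2$ on $A_s^{4\Lambda'}$ for all large $s$. We will show that any two of them, $\phi$ and $\phi'$, are close.

Let $b^s=-t/s-C_2$, with $C_2$ so large that $b^s\le-m\log(t/s)-C_1-2$ for all $t$. Put $\tilde\phi=(1-\delta)\phi'+\delta b\le\phi'$. Choose $\delta$ so that $(1-\delta)^ne^\eta>1$ and $\tilde\phi\ge\phi'-\eta$ on $A_s^{\kappa\Lambda}$. The function $\tau-m\log\tau$ tends to $+\infty$ at both $0$ and $\infty$. So we can choose $\Lambda'$ such that $\tilde\phi<\phi$ on $A_s^{4\Lambda'}\setminus A_s^{\Lambda'}$. These choices do not depend on $\cH$.

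Let $G$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\eta]$ and to $1$ on $[2\eta,\infty)$. Then $h=G(\tilde\phi-\phi)$, extended by zero outside $A_s^{\Lambda'}$, belongs to $\cA$. Integrating by parts and using $G'\ge0$, we find
\[(1-\delta)^n\int h^s(dd^c\phi'^s)^n\le\int h^s(dd^c\tilde\phi^s)^n\le\int h^s(dd^c\phi^s)^n .\]
After multiplication by $s^n$, both outer terms converge by Lemma \ref{limits}(2). We evaluate the left limit along the $s$ assigned to $\phi'$, and the right limit along the $s$ assigned to $\phi$. The function $h^s$ is admissible with a constant independent of $\eps$, because $\phi^s$ and $\tilde\phi^s$ are bounded PSH functions. Hence \eqref{cont}, the equation $s^n(dd^c\varphi_s)^n=e^{\varphi_s}\mu_s$ and Lemma \ref{limits}(1) give
\[\int_\cC\hat h\big((1-\delta)^ne^{\hat\phi'}-e^{\hat\phi}\big)d\lambda\le C\eps ,\]
with $C$ independent of $\eps$. Where $\hat h\neq0$ we have $\hat\phi'\ge\hat\phi+\eta$. So $\int\hat h\,d\lambda\le C\eps$.

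On $A_s^{\kappa\Lambda}$ we have $h^s=1$ wherever $\phi'^s\ge\phi^s+3\eta$. For large $s$ assigned to $\phi$, it follows that
\[\int_{A_s^{\kappa\Lambda}}(\phi'^s-\varphi_s-3\eta-\eps)_+\,d\mu_s\le C\eps .\]
If $\eps$ is small, Lemma \ref{mean} gives $\phi'^s\le\varphi_s+4\eta\le\phi^s+5\eta$ on $A_s^\Lambda$ for these $s$. By Lemma \ref{limits}(3), $\phi'^s\le\phi^s+6\eta$ on $A_s^\Lambda$ for all large $s$. The reverse inequality holds by symmetry. So any one element of $\cH$ is within $7\eta$ of $\varphi_s$ on $A_s^\Lambda$ for all large $s$. Since $\eta$ is arbitrary, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Proposition \ref{conv} with $\eta<1$ and $\Lambda$ large, and put
\[f_j(s,x)=u_j(x)/s+c_j-m\log s .\]
For $x$ near $p$ and $t=t(x)$, we have
\begin{equation}\label{scale}
|\varphi(x)-\max_jf_j(s,x)|\le\eta\qquad\text{for all }s\in[t/\Lambda,\Lambda t].
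\end{equation}
Suppose $j$ realizes the maximum at $s=t$. Then $f_j(et,x)\le f_j(t,x)+2$, which gives $0\le-u_j(x)/t\le(m+2)/(1-e^{-1})$. By \eqref{C0}, it follows that $|c_j|\le C_3$, with $C_3$ independent of $\Lambda$ and $\eta$. Let $J=\{j:|c_j|\le C_3\}$.

The function $f_j(\cdot,x)$ attains its maximum at $s_*=-u_j(x)/m$, and
\[f_j(s_*,x)=-m\log(-\gamma_ju_j(x)),\qquad\gamma_j=e^{1-c_j/m}/m .\]
We claim that $f_j(s_*,x)\le\varphi(x)+\eta$ for $j\in J$ if $\Lambda$ is large. For $s_*\in[t/\Lambda,\Lambda t]$ this is \eqref{scale}. If $s_*>\Lambda t$, then $f_j(s_*,x)\le C_3-m\log(\Lambda t)\le\varphi(x)$. If $s_*<t/\Lambda$, then
\[f_j(t/\Lambda,x)\ge-m-C_3-m\log(t/\Lambda)>\varphi(x)+1,\]
which contradicts \eqref{scale}. The claim, together with \eqref{scale} at $s=t$, shows that
\[\big|\varphi+m\log\big(-\max_{j\in J}\gamma_ju_j\big)\big|\le\eta\quad\text{near }p .\]
Replace the $\gamma_j$ by nearby rational numbers. The maximum then differs by a bounded function from $L^{-1}\log\sum_Je^{L\gamma_ju_j}$, which lies in $\cP$ for a sufficiently divisible integer $L$. This proves the first assertion.

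Put $\rho=-e^{-\varphi/m}$. For $k\ge2$ choose $u^{(k)}\in\cP$ with $|u^{(k)}/\rho-1|\le1/k$ near $p$. Choose constants $B_k$ with $(1+2/k)u^{(k)}-B_k\le\rho-k$ on $\cU\setminus\{p\}$. The supremum $u$ of these functions is locally a finite maximum on a punctured neighborhood of $p$. So $u$ is PSH, and $u/\rho\to1$ at $p$. Potentials with different boundary values differ by $o(1)$, as we saw in the proof of Corollary \ref{cor}. Hence the same $u$ serves for all of them.
\end{proof}

\section{Collapsing at the cusp}

\subsection{The gradient of the potential.}
We first show that $\nabla\varphi$ acts on model functions by changing the scale.

\begin{proposition}\label{euler}
We have $\limsup_{x\to p}Q\le m$ and $\int_{A_s^\Lambda}|Q-m|\,dV_s\to0$. For every $h\in\cA$,
\[\big\|\langle\nabla\varphi,\nabla h^s\rangle-s\,\partial_sh^s\big\|_{L^2(V_s)}\to0 .\]
\end{proposition}

\begin{proof}
Let $\xi=\nabla^{1,0}\varphi$ and $\rho_s=\rho/s=-e^{-\varphi_s/m}$. Then
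\begin{equation}\label{ddrho}
dd^c\rho_s=\frac{|\rho_s|}m\Big(\omega-\frac1m\sqrt{-1}\partial\varphi\wedge\bar\partial\varphi\Big).
\end{equation}
Choose $u\in\cP$ with $|u/\rho-1|\le\eps$ near $p$, and put $f=u/s-\rho_s$. Let $\chi=\chi(\varphi_s)\ge0$ be a compactly supported cut-off equal to $1$ on $A_s^\Lambda$. Constants below are independent of $\eps$. On any fixed annulus, $\int|\nabla f|^2dV_s\le C\eps$ by \eqref{energy}. Also $\int S^2dV_s\le C$, by integrating \eqref{bochner} against a cut-off.

Put $\zeta=\chi\,(Q-m)_+$. Using \eqref{ddrho} and $dd^cu\ge0$, and then integrating by parts once, we get
\[\int\zeta\,\frac{|\rho_s|}{m^2}\,Q(Q-m)\,dV_s\le\int\zeta f_{i\bar j}\xi^i\bar\xi^j\,dV_s\le C\int_{\operatorname{supp}\chi}|\nabla f|(1+S)\,dV_s\le C\sqrt\eps .\]
Thus $(Q-m)_+\to0$ in $L^2(A_s^\Lambda,V_s)$ for every $\Lambda$. Since $\Delta Q\ge-C$, Lemma \ref{mean} gives $\limsup Q\le m$.

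The form $dd^cu$ extends smoothly to a resolution. Hence for any PSH function $u'$ that is smooth off $p$, the measure $dd^cu'\wedge(dd^cu)^{n-1}$ has finite mass on a punctured neighborhood of $p$. Therefore
\begin{equation}\label{tail}
\int\chi\,dd^cu'\wedge(dd^cu)^{n-1}\to0\qquad(s\to\infty).
\end{equation}
By \eqref{ddrho}, $s^n(dd^c\rho_s)^n=(|\rho_s|/m)^n(1-Q/m)V_s$. By \eqref{cont} and \eqref{tail} with $u'=u$, its integral against $\chi$ tends to $0$. Since $Q\le m+o(1)$, we get $\int\chi|Q-m|\,dV_s\to0$.

Now let $u_1\in\cP$, $u'=-\sqrt{u_1u}$ and $\alpha=dd^cu'/s$. Then
\[\alpha\ge\frac{|u'|}{4s}\sqrt{-1}\,\partial\log(u_1/u)\wedge\bar\partial\log(u_1/u)\ge0,\]
and \eqref{ddrho} gives
\[\alpha\wedge(dd^c\rho_s)^{n-1}=\frac1n\Big(\frac{|\rho_s|}m\Big)^{n-1}\Big(\frac1m\alpha_{i\bar j}\xi^i\bar\xi^j+\Big(1-\frac Qm\Big)\tr_\omega\alpha\Big)\omega^n .\]
By \eqref{cont} and \eqref{tail}, the integral of the left side against $s^n\chi$ is at most $C\eps+o(1)$. Since $Q\le m+o(1)$ and $\int\chi\tr_\omega\alpha\,dV_s\le C$, we obtain
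\[\int\chi\,|\xi\log(u_1/u)|^2dV_s\le C\eps+o(1).\]
Next, $\xi u/s=-\rho_sQ/m+\xi f$. So $\xi\log(-u)=-1+O(\sqrt\eps)+o(1)$ in $L^2(A_s^\Lambda,V_s)$. As $\eps$ is arbitrary, $(\xi u_1+u_1)/s\to0$ in this space. The chain rule gives the last assertion.
\end{proof}

\subsection{Density of model functions.}

\begin{lemma}\label{dense}
Given $\Lambda,L,\eta$, there is a finite set $\cA_0\subset\cA$ with the following property. If $s$ is large and $f$ is smooth and supported in $A_s^\Lambda$, with $|f|+|\Delta f|\le L$, then $\|h^s-f\|_{W^{1,2}(g,V_s)}\le\eta$ for some $h\in\cA_0$.
\end{lemma}

\begin{proof}
All integrals are taken with respect to $V_s$, and constants are independent of the small parameter $\eps$. Choose a cut-off $\chi_0(\varphi_s)\ge0$ which is at least $L$ on $A_s^\Lambda$ and is supported in an annulus $A_s^{\Lambda_1}$. Since $Q$ is bounded, $\varphi_s-\eps\chi_0(\varphi_s)$ is PSH for small $\eps$. Let $\psi$ be the largest PSH function below $\beta=\varphi_s+\eps f$. Then $\psi\ge\varphi_s-\eps\chi_0(\varphi_s)$. So $w=\beta-\psi$ is supported in $A_s^{\Lambda_1}$, and $0\le w\le C\eps$.

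The measure $(dd^c\psi)^n$ is carried by the contact set $\{\psi=\beta\}$. On this set $dd^c\beta\ge0$ and $(dd^c\psi)^n\le(dd^c\beta)^n$; this local fact follows from the Bedford-Taylor maximum principle, see \cite{DT}. By the arithmetic-geometric mean inequality,
\[(dd^c\psi)^n=F\omega^n,\qquad0\le F\le R:=e^{\eps\Delta f}.\]
Stokes' theorem gives $\int(F-1)=0=\int\Delta f$. Hence $\int(R-F)\le C\eps^2$. By \cite{Di},
\[\Delta\psi\ge nF^{1/n}\ge nR^{1/n}-C(R-F)\ge\Delta\beta-C(R-F).\]
The measure $\Delta w$ has total mass zero, so $\int|\Delta w|\le C\eps^2$. Therefore $\int|\nabla w|^2\le C\eps^3$. The identity $n\int w^2=-2\int w\langle\nabla w,\nabla\varphi\rangle$ then gives $\int w^2\le C\eps^3$.

Let $\chi=\chi(\varphi_s)$ be a cut-off equal to $1$ on $A_s^{2\Lambda_1}$. Apply Lemma \ref{approx} to $\psi$ on a larger annulus, and then Lemma \ref{mean} to $\phi^s-\beta$. This gives $\phi$, in a finite set of model functions, such that on the support of $\chi$
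\[\psi-\eps^3\le\phi^s\le\beta+\eps^3,\qquad\int(\phi^s-\psi)_+\le\eps^3 .\]
The function $w'=\phi^s-\psi+\eps^3$ satisfies $0\le w'\le C\eps$ and $\int w'\le C\eps^3$ there. Also $-\Delta w'\le\Delta\psi\le C+|\Delta w|$. Hence
\[\int\chi^2|\nabla w'|^2=-\int\chi^2w'\Delta w'+\frac12\int w'^2\Delta\chi^2\le C\eps^3 .\]

By Theorem \ref{main2} and \eqref{energy}, there is a model function $\phi_0^s=-m\log(-u/s)$ with $|\phi_0^s-\varphi_s|\le\eps^3$ and $\int|\nabla(\phi_0^s-\varphi_s)|^2\le C\eps^3$ on $A_s^{2\Lambda_1}$. Thus $(\phi^s-\phi_0^s)/\eps-f$ has squared $W^{1,2}$-norm at most $C\eps$ on $A_s^{2\Lambda_1}$. On the part of this annulus outside $A_s^{\Lambda_1}$ it is uniformly $O(\eps^2)$. Take $h^s=\chi_1(t/s)(\phi^s-\phi_0^s)/\eps$, where $\chi_1(t/s)$ equals $1$ on $A_s^{\Lambda_1}$ and is supported in $A_s^{2\Lambda_1}$. By \eqref{energy}, $\|h^s-f\|_{W^{1,2}}^2\le C\eps$.
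\end{proof}

\subsection{Proof of Theorem \ref{main3}.}
Modify $g$ near $\partial\cU$ to obtain a complete Riemannian manifold with Ricci curvature bounded from below. Let $x_j\to p$ and $s_j=t(x_j)$. After passing to a subsequence, the spaces with measures $V_{s_j}$ and base points $x_j$ converge in the pointed measured Gromov-Hausdorff topology to an $\mathrm{RCD}(K,2n)$ space $(M_\infty,d,V_\infty)$. We may also assume that $\varphi_{s_j}$ converges to a function $\varphi_\infty$. By Propositions \ref{vol} and \ref{euler}, $\varphi_\infty$ is proper and $\sqrt m$-Lipschitz. Write $\Ch(f)=\int|\nabla f|^2dV_\infty$. We use the following standard results.

\begin{itemize}
\item[(R1)] A sequence that is bounded in $W^{1,2}$ and supported in balls of bounded radius about $x_j$ is precompact for strong $L^2$-convergence. The energy is lower semicontinuous, and the heat flows converge \cite{GMS,AH}.
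\item[(R2)] If $f_j\to f$ in $L^2$ and $\Delta f_j$ is bounded in $L^2$, the convergence is strong in $W^{1,2}$. If in addition the $f_j$ are uniformly Lipschitz and $h_j\to h$ weakly in $W^{1,2}$, then $\langle\nabla f_j,\nabla h_j\rangle\to\langle\nabla f,\nabla h\rangle$ weakly in $L^2$ \cite{AH}.
\item[(R3)] On an RCD space, an almost everywhere bound on $|\nabla f|$ over an open set gives the same local Lipschitz bound. An isomorphism of measure spaces between two RCD spaces which preserves $\Ch$ agrees almost everywhere with an isometry \cite{AGS}, \cite[Proposition 4.20]{Gi}.
\end{itemize}

\smallskip\noindent\textbf{Step 1: The limit is unique.}
With $u_\eps$ as in Theorem \ref{main2}, the functions $-m\log v(u_\eps)$ converge uniformly on $\cC$ to a continuous function $\Phi$. It satisfies $\Phi(av)=\Phi(v)-m\log a$. Put $\hat V=e^\Phi\lambda$. For $h\in\cA$, Lemmas \ref{CLN} and \ref{limits} and Theorem \ref{main2} show that $\int h^sdV_s\to\int\hat h\,d\hat V$, and that the limit
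\[\cE(h)=\lim_{s\to\infty}\int|\nabla h^s|^2dV_s=-n\lim_{s\to\infty}s^n\int h^s\,dd^ch^s\wedge(dd^c\varphi_s)^{n-1}\]
exists. Neither $\hat V$ nor $\cE$ depends on the sequence $x_j$ or on the boundary values.

Fix a nonprincipal ultrafilter on the indices $j$. By (R1), $h^{s_j}$ has a strong $L^2$-limit $\iota(h)$ along it, and $\Ch(\iota h)\le\cE(h)$. The map $\iota$ is an algebra homomorphism with $\int\iota h\,dV_\infty=\int\hat h\,d\hat V$. The functions $\hat h$ separate the points of $\cC$, so they are dense in $L^2(\hat V)$. Hence $\hat h\mapsto\iota h$ extends to an isometric embedding $L^2(\cC,\hat V)\to L^2(M_\infty,V_\infty)$.

Consider the functions $f=\chi(\varphi_\infty)e^{\tau\Delta}f_0$, where $\chi$ is a cut-off, $\tau>0$, and $f_0$ is Lipschitz with compact support. They are dense in $W^{1,2}(M_\infty)$. Approximate $f_0$ by uniformly Lipschitz functions $f_{0,j}$ with uniformly bounded supports, and put $f_j=\chi(\varphi_{s_j})e^{\tau\Delta}f_{0,j}$. The Li-Yau heat kernel estimates bound $|f_j|+|\Delta f_j|$ uniformly. By (R1) and (R2), $f_j\to f$ strongly in $W^{1,2}$. Lemma \ref{dense} now gives $h\in\cA$ with
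\[\|\iota h-f\|_{L^2}\le\eta,\qquad\cE(h)^{1/2}\le\Ch(f)^{1/2}+\eta .\]
It follows that the embedding is onto, that $\iota(\cA)$ is dense in $W^{1,2}(M_\infty)$, and that
\begin{equation}\label{relax}
\Ch(f)=\inf\Big\{\liminf_k\cE(h_k):\ h_k\in\cA,\ \iota h_k\to f\text{ in }L^2\Big\}.
\end{equation}
Since it is multiplicative, the isometry of $L^2$-spaces comes from an isomorphism of measure spaces $(M_\infty,V_\infty)\cong(\cC,\hat V)$. Under this isomorphism $\varphi_\infty=\Phi$, and by \eqref{relax} the energy $\Ch$ is determined by $\cE$. By (R3), all limits $(M_\infty,d,V_\infty,\varphi_\infty)$ are isomorphic.

\smallskip\noindent\textbf{Step 2: Scaling acts by isometries.}
For $a>0$ put $h_a^s=h^{s/a}$. Then $\hat h_a(v)=\hat h(av)$, and
\[\cE(h_a)=a^n\cE(h),\qquad\int\hat h_a\,d\hat V=a^n\int\hat h\,d\hat V .\]
So the map $v\mapsto av$ multiplies the measure and the energy by the same factor. By (R3) it induces an isometry of $M_\infty$. Let $\Theta_\tau$ be this isometry for $a=e^{\tau/\sqrt m}$. These maps form a one-parameter group. The $1$-Lipschitz function $r=-\varphi_\infty/\sqrt m$ satisfies $r\circ\Theta_\tau=r+\tau$.

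By Proposition \ref{euler} and (R2), for $f\in\iota(\cA)$ we have
\begin{equation}\label{flow}
f\circ\Theta_\tau-f=\int_0^\tau\langle\nabla r,\nabla f\rangle\circ\Theta_\sigma\,d\sigma\quad\text{almost everywhere.}
\end{equation}
By density and a cut-off argument, this holds for all Lipschitz functions $f$. Taking $f=r$ gives $|\nabla r|=1$ almost everywhere. Taking $f=d(x,\cdot)$ gives $d(x,\Theta_\tau x)\le|\tau|$.

\smallskip\noindent\textbf{Step 3: Splitting.}
Let $Z=\{r=0\}$, which is compact, and identify $M_\infty$ with $\R\times Z$ by means of the flow. The quotient metric $d_Z(z,z')=\min_\tau d(z,\Theta_\tau z')$ is geodesic. Let $d_0$ be the product metric on $\R\times Z$.

The function $f=d_Z(z_0,\cdot)$ is $1$-Lipschitz and flow invariant. So $\langle\nabla r,\nabla f\rangle=0$ by \eqref{flow}. By (R3), $\alpha r+\beta f$ is $1$-Lipschitz whenever $\alpha^2+\beta^2=1$. Hence $d\ge d_0$. This forces the minimum defining $d_Z$ to occur at $\tau=0$, so $d=d_Z$ on each level set of $r$. In particular $d\le\sqrt2\,d_0$.

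Conversely, let $f$ be $1$-Lipschitz for $d$. We show that it is $1$-Lipschitz for $d_0$. After mollifying along the flow, we may assume that its derivative $f'$ along the flow is continuous. By \eqref{flow}, $f'=\langle\nabla r,\nabla f\rangle$ almost everywhere. Fix $x$ and put $\alpha=f'(x)$. Near $x$ we have $|\nabla(f-\alpha r)|^2\le1-\alpha^2+o(1)$. By (R3), as $x'\to x$,
\[|f(x')-f(x)|\le|\alpha|\,|r(x')-r(x)|+\big(\sqrt{1-\alpha^2}+o(1)\big)d_Z(x,x')+o(d_0(x,x'))\le(1+o(1))\,d_0(x,x').\]
Since $d_0$ is a length metric, $f$ is $1$-Lipschitz for $d_0$. Thus $d=d_0$.

\smallskip\noindent\textbf{Step 4: Dimension.}
Let $k$ be the dimension of $M_\infty$. By \cite{CC,CN}, up to a null set $M_\infty$ is $k$-rectifiable and its cotangent bundle has rank $k$. Fix an open $\nu$-dimensional cone $\sigma\subset\cC$ with coordinates $\eta_i=v(D_i)$. The divisors $-\sum b_jD_j$ and $-\sum b_jD_j-\delta D_i$ are $\pi$-ample for rational $b_j$ and small rational $\delta$. So $v(D_i)$ is a difference of two functions $v(u)$ with $u\in\cP$, and it belongs to $W^{1,2}_{\rm loc}(M_\infty)$.

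On $\sigma$ every $\hat h$ is a piecewise smooth function of $\eta_1,\dots,\eta_\nu$. Since $\iota(\cA)$ is dense in $W^{1,2}$, the $d\eta_i$ span the cotangent bundle almost everywhere on $\sigma$. So $k\le\nu$. On the other hand, Sobolev functions are Lipschitz on each of countably many sets covering almost all of $M_\infty$. The map $\eta:\sigma\to\R^\nu$ pushes $V_\infty|_\sigma$ forward to a nonzero absolutely continuous measure. So $k\ge\nu$.

If $Z$ is not a point, every tangent cone of $\R\times Z$ contains a half-plane, and then $k\ge2$. Hence $Z$ is a point exactly when $\nu=1$.

\smallskip\noindent\textbf{Step 5: Distance.}
Proposition \ref{euler} gives $\limsup Q=m$, and hence $d_g(x,\partial\cU)\ge(1-o(1))|\varphi(x)|/\sqrt m$. By Step 2, every point $x$ near $p$ is within distance $1+o(1)$ of a point where $\varphi$ is larger by $\sqrt m+o(1)$. Iterating this gives the opposite inequality. Finally, $|\varphi|=m\log t+O(1)$ by \eqref{C0}. This completes the proof of Theorem \ref{main3}. \qed

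\section{Discussion of the topology of the limit}

The proof identifies $\R\times Z$, up to null sets, with the cone $\cC$ carrying the measure $e^\Phi\lambda$ and the Dirichlet form \eqref{relax}. To obtain the full statement conjectured in \cite{Sp}, one would need this identification to be a homeomorphism. In particular the coordinates $v(D_i)$ would have to be continuous on $\R\times Z$, and we only know that they lie in $W^{1,2}_{\rm loc}$. This appears to require strict convexity of $\Phi$, as in the Kontsevich-Soibelman conjecture for Calabi-Yau degenerations. We leave it open when $\nu\ge2$.

\end{document}
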